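# Co-transition, fusion, and positivity in the K-theory of affine Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Weigandt's co-transition method for changing bases between Schubert and Grothendieck polynomials to affine permutations. This gives cancellation-free rules in both directions and proves Conjecture 7.21(2) of Lam, Schilling and Shimozono. We then prove the other open part, Conjecture 7.21(1). Its signs come from a separate geometric argument, which works equivariantly in every Lie type. That argument also proves Kumar's conjecture on the Pontryagin product, and hence the positivity conjecture for the equivariant quantum K-theory of complete flag varieties.

## 1. Results

### 1.1 The problem

Fix $n=k+1\ge2$. Let $W$ be the group of bijections $w:\mathbb Z\to\mathbb Z$ with $w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$. Congruences between integers are modulo $n$. For $a\not\equiv b$, let $t_{a,b}$ be the periodic transposition, and put $s_i=t_{i,i+1}$. Let $W^0=\{w:w(1)<\dots<w(n)\}$.

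Let $\partial_i$ and $T_i$ generate the nil-Coxeter and $0$-Hecke algebras of $W$, with $\partial_i^2=0$ and $T_i^2=-T_i$. For $A\subsetneq\mathbb Z/n$, let $\partial_A$ and $T_A$ be the products over $A$ in which $i+1$ precedes $i$ whenever both occur. Put $\mathbf h_r=\sum_{|A|=r}\partial_A$ and $\mathbf k_r=\sum_{|A|=r}T_A$. Lam's affine Stanley symmetric functions $F_w$ and affine stable Grothendieck polynomials $G_w$ [La1] are defined by

$$\prod_{j\ge1}\sum_{r=0}^k y_j^r\mathbf h_r=\sum_wF_w\,\partial_w,\qquad \prod_{j\ge1}\sum_{r=0}^k y_j^r\mathbf k_r=\sum_wG_w\,T_w.\tag{1}$$

For $v\in W^0$, the $F_v$ are the affine Schur functions. The bases of $\mathbb Z[h_1,\dots,h_k]$ dual to $(F_v)_{v\in W^0}$ and $(G_v)_{v\in W^0}$ are the $k$-Schur functions $s_v^{(k)}$ and the K-$k$-Schur functions $g_v$.

Lam, Schilling and Shimozono made a list of positivity conjectures about these functions [LSS, Conjectures 7.20 and 7.21]. Baldwin and Kumar [BK] proved those on products of the $G_v$. Blasiak, Morse and Seelinger [BMS] proved those on branching. Bai and Guo [BG] recently proved that $g_v$ is $k$-Schur positive. To my knowledge, two statements remained open:

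- **7.21(1).** Every $G_w$ is a finite alternating combination of the $G_v$, $v\in W^0$.
- **7.21(2).** Every $G_v$, $v\in W^0$, is an alternating combination of affine Schur functions.

### 1.2 The change of basis

Call $p\in\mathbb Z$ a *minimum* of $u$ if $u(p)<u(b)$ for all $b>p$. Call it a *pivot* if also $u(p-1)>u(p)$. Every $u\ne e$ has a pivot: take the position of the smallest value to the right of a descent. Let $p(u)$ be the least pivot in $[1,n]$.

A *$p$-chain* of length $m\ge0$ from $u$ is a sequence $a_1<\dots<a_m<p$, with $a_j\not\equiv p$, such that
$$u_j=u\,t_{a_1,p}\cdots t_{a_j,p}\quad\text{has length }\ell(u)-j\quad(0\le j\le m).$$
Its endpoint is $u_m$.

For each $p(u)$-chain of positive length, draw an edge from $u$ to its endpoint, labelled $p(u)-1$. The *word* of a directed path from $u$ to $e$ lists its labels in reverse order. The path is *saturated* if it has $\ell(u)$ edges.

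**Theorem A.** Let $a_{u,w}$ count the saturated paths from $u$ to $e$ whose word has Demazure product $w$. Let $b_{u,w}$ count all paths from $u$ to $e$ whose word is a reduced word of $w$. For every $w\in W$,
$$G_w=\sum_u(-1)^{\ell(u)-\ell(w)}a_{u,w}F_u,\qquad F_w=\sum_ub_{u,w}G_u.$$
If $w\in W^0$, only $u\in W^0$ occur. In particular, Conjecture 7.21(2) holds. Dually, for $u\in W^0$,
$$s_u^{(k)}=\sum_{w\in W^0}(-1)^{\ell(u)-\ell(w)}a_{u,w}\,g_w,\qquad g_u=\sum_{w\in W^0}b_{u,w}\,s^{(k)}_w.$$

The second expansion extends the theorem of Bai and Guo to all affine permutations, with an explicit rule.

For example, take $n=3$ and $u=s_1s_2s_0$. The saturated paths have words $120,220,200,100,000$. In partition notation, $s^{(2)}_{111}=g_{111}-2g_{11}-g_2+g_1$.

**Theorem B.** Conjecture 7.21(1) holds. That is, $G_w=\sum_{v\in W^0}(-1)^{\ell(v)-\ell(w)}m_{v,w}G_v$, where the $m_{v,w}$ are nonnegative integers and only finitely many are nonzero.

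### 1.3 All Lie types

Here and in Section 3, $\mathsf G\supset\mathsf B\supset\mathsf T$ is a simple complex group with simple roots $\alpha_1,\dots,\alpha_r$. Its affine Weyl group is $W$, and $W^0$ is the set of minimal representatives of $W/W_{\rm fin}$.

Let $\mathcal O_u,\mathcal I_u\in K_{\mathsf T}(\mathrm{Fl})$ be the classes of the structure sheaf and the boundary ideal sheaf of the Schubert variety $X_u$ in the affine flag variety. For $v\in W^0$, write $\bar X_v,\bar{\mathcal O}_v,\bar{\mathcal I}_v$ for the analogues in the affine Grassmannian $\mathrm{Gr}$.

Put $Q=\operatorname{Frac}R(\mathsf T)$. Localization embeds $K_{\mathsf T}(\mathrm{Fl})$ in $\bigoplus_{y\in W}Qy$, and $K_{\mathsf T}(\mathrm{Gr})$ in the span of the translations $t^\lambda$. The Pontryagin product, and its action on $K_{\mathsf T}(\mathrm{Fl})$, extend the multiplication of $W$ bilinearly over $Q$ [LSS]. Put
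$$\mathcal P=\mathbb Z_{\ge0}[e^{\alpha_1}-1,\dots,e^{\alpha_r}-1].$$

**Theorem C.** Let $v\in W^0$ and $u,w\in W$. Both of the following lie in $(-1)^{\ell(u)+\ell(v)-\ell(w)}\mathcal P$:

- (a) the coefficient of $\mathcal O_w$ in $\bar{\mathcal O}_v\cdot\mathcal O_u$;
- (b) the coefficient of $\mathcal I_w$ in $\bar{\mathcal I}_v\cdot\mathcal I_u$.

**Corollary D.**

1. For $u,v,w\in W^0$, the coefficient of $\bar{\mathcal O}_w$ in $\bar{\mathcal O}_v\bar{\mathcal O}_u$ lies in $(-1)^{\ell(u)+\ell(v)-\ell(w)}\mathcal P$.
2. The structure constants of $QK_{\mathsf T}(\mathsf G/\mathsf B)$, in the basis of structure sheaves of opposite Schubert varieties, satisfy
$$(-1)^{\ell(x)+\ell(y)-\ell(z)}N_{x,y}^{z,d}\in\mathbb Z_{\ge0}[e^{-\alpha_1}-1,\dots,e^{-\alpha_r}-1].$$

Part 1 is [Ku2, Conjecture 1.3]. Part 2 is the complete flag case of [BCMP1, Conjecture 2.2]. It was known in degree zero [Br, AGM], for Chevalley products [LNS], and for type A Pieri products [FGLX]. The non-equivariant analogue is known for minuscule varieties [BCMP2]. We make no claim for general $\mathsf G/\mathsf P$.

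### 1.4 Sources of the ideas

For finite permutations, the two changes of basis are due to Lenart and Lascoux. Weigandt [We, §6] reproves them by combining Knutson's co-transition recurrence for one basis with the divided difference operator of the other. Her induction starts at the longest permutation, which has no affine analogue. We run it in the dual module, starting at the identity, with pivots in place of her addable cells.

Theorem C does not use co-transition. It combines Beilinson–Drinfeld fusion with the vanishing method of Brion [Br] and the mixing spaces of Anderson, Griffeth and Miller [AGM].

## 2. Affine co-transition

Let $R=\mathbb Z[\beta][x_1,\dots,x_n]$, with $x_{i+n}=x_i$. In $\operatorname{Frac}(R)\rtimes W$, put
$$\partial_i=(x_i-x_{i+1})^{-1}(1-s_i),\qquad z_i=1-\beta x_i,\qquad T_i=z_i\partial_i.$$
These are the usual divided difference and Demazure elements. Both families satisfy the braid relations, and $\mathbb A=\bigoplus_wR\,\partial_w$ is a ring. We have $\partial_i^2=0$, $T_i^2=-\beta T_i$, and
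$$\partial_ix_i=x_{i+1}\partial_i+1,\qquad \partial_ix_{i+1}=x_i\partial_i-1,\qquad T_iz_{i+1}=z_i(T_i+\beta).$$
The other variables commute with $\partial_i$.

**Lemma 1.** If $p$ is a minimum of $u$, then
$$T_uz_p=z_{u(p)}\sum\beta^mT_v,$$
summed over the $p$-chains from $u$, where $m$ is the length and $v$ the endpoint.

*Proof.* We use two observations.

(i) Suppose $q\not\equiv p$ is a minimum at the start of a $p$-chain. Then no $a_j\equiv q$, and $q$ remains a minimum throughout. Indeed, a step $y\to yt_{a,p}$ requires $y(a)>y(p)$. So $a$ is not a minimum of $y$, and each exchange moves the larger value to the right.

(ii) If $y$ covers $y'$ in Bruhat order, $s$ is simple, $ys<y$ and $y'\ne ys$, then $y's<y'$. This is the lifting property.

Induct on $\ell(u)$; the case $u=e$ is clear. Choose a pivot $q$ of $u$, taking $q=p$ if $q\equiv p$. Put $s=s_{q-1}$, $w=us$ and $p'=s(p)$. Note that $p\not\equiv q-1$, because $q-1$ is not a minimum of $u$. Both $p'$ and $q-1$ are minima of $w$, and $w(p')=u(p)$.

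We claim that $(a_j)\mapsto(s(a_j))$ is a bijection between

- the $p$-chains from $u$ with no step equal to $s$, and
- the $p'$-chains from $w$ whose endpoint $v$ satisfies $vs>v$.

The only pairs of integers whose order $s$ reverses are the periodic translates of $(q-1,q)$.

In a chain of the first kind no $a_j\equiv q$, by (i) or by definition. So $s$ preserves the inequalities $a_1<\dots<a_m<p$. By (ii), $u_js<u_j$ for all $j$. Hence the $u_js$ form a chain of the second kind.

In a chain of the second kind no entry is congruent to $q-1$, again by (i) or by definition. So $s$ preserves the inequalities, and no step equals $s$. By (ii), a descent $w_js<w_j$ would persist to the endpoint. Hence $w_js>w_j$ for all $j$, and the $w_js$ form a chain of the first kind. This proves the claim.

Suppose $p\not\equiv q$. Then $T_uz_p=(T_wz_p)T_{q-1}$, and no $p$-chain from $u$ has a step equal to $s$. By (i), every endpoint $v$ of a $p$-chain from $w$ has $vs>v$. Induction and the claim give the formula.

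Suppose $p=q$. Then $T_uz_p=(T_wz_{p-1})(T_{p-1}+\beta)$. The product $T_v(T_{p-1}+\beta)$ is $T_{vs}+\beta T_v$ if $vs>v$, and zero otherwise. Under the claim, its two terms correspond to a chain from $u$ that avoids $s$ and to the extension of that chain by $a=p-1$. These are all the $p$-chains from $u$. ∎

**Lemma 2 (co-transition).** Let $p$ be a pivot of $u$. With sums over $p$-chains from $u$,
$$T_u=z_{u(p)}\sum_{m\ge1}\beta^{m-1}\,T_v\,\partial_{p-1},\qquad z_{u(p)}\,\partial_u=\sum_{m=1}\partial_v\,T_{p-1}.\tag{2}$$

*Proof.* Subtract $T_u$ from both sides of Lemma 1 and divide by $\beta$:
$$-T_ux_p=-x_{u(p)}T_u+z_{u(p)}\sum_{m\ge1}\beta^{m-1}T_v.$$
Setting $\beta=0$ gives
$$-\partial_ux_p=-x_{u(p)}\partial_u+\sum_{m=1}\partial_v.$$
Put $i=p-1$. Both $T_u$ and $\partial_u$ have $\partial_i$ as a right factor, and
$$\partial_ix_p\partial_i=\partial_ix_pT_i=-\partial_i,\qquad \partial_iT_i=-\beta\partial_i.$$
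Multiply the first identity on the right by $\partial_i$, and the second by $T_i$. ∎

Now set $\beta=1$. Let $\mathfrak m=\sum_ix_i\mathbb A$, and let $M=\mathbb A/\mathfrak m$, a right $\mathbb A$-module. The classes $[\partial_w]$ form a $\mathbb Z$-basis of $M$. So do the $[T_w]$, since $[T_w]$ is $[\partial_w]$ plus shorter terms.

**Lemma 3.** We have $\sum_wF_w[\partial_w]=\sum_wG_w[T_w]$.

*Proof.* In $T_A$, each factor $z_i$ commutes with everything to its left. Thus $T_A=(\prod_{i\in A}z_i)\partial_A$, and $\mathbf k_r-\mathbf h_r\in\mathfrak m$.

Next we show $\mathbf h_rx_p\in\mathfrak m$, following Lam [La2]. If $p-1\in A$, then $[\partial_Ax_p]=-[\partial_{A\setminus\{p-1\}}]$. Otherwise $[\partial_Ax_p]=\sum_j[\partial_{A\setminus\{j\}}]$, where $j$ ranges over the maximal run $p,p+1,\dots$ in $A$, which may be empty. Sum over $|A|=r$. Only sets $B$ of size $r-1$ avoiding $p-1$ occur. Each occurs once negatively, from $B\cup\{p-1\}$. Each occurs once positively, from adjoining the first of $p,p+1,\dots$ missing from $B$; that element is not $p-1$, since $|B|\le n-2$. So the sum vanishes.

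It follows that $\mathbf h_r\mathfrak m\subset\mathfrak m$. If $[K]=[K']$, then $[\mathbf k_rK]=[\mathbf h_rK]=[\mathbf h_rK']$. By induction, $[\mathbf k_{r_1}\cdots\mathbf k_{r_j}]=[\mathbf h_{r_1}\cdots\mathbf h_{r_j}]$. Now apply (1). ∎

**Proof of Theorem A.** In $M$, the left factors $z_{u(p)}$ in (2) disappear. Iterating (2) gives
$$[\partial_u]=\sum_w(-1)^{\ell(u)-\ell(w)}a_{u,w}[T_w],\qquad [T_u]=\sum_wb_{u,w}[\partial_w].$$
Substitute each into Lemma 3 and compare coefficients. This gives the two expansions.

The $[\partial_u]$ with $us_i<u$ span $M\partial_i$, and the corresponding $[T_u]$ span $MT_i$. Since $x_i$ acts locally nilpotently on $M$, the element $z_i$ acts invertibly. Hence $MT_i=M\partial_i$. So if $a_{u,w}$ or $b_{u,w}$ is nonzero, every right descent of $u$ is one of $w$. In particular, $w\in W^0$ forces $u\in W^0$. The last two formulas follow by duality. ∎

## 3. Fusion

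The coefficients in Theorem C involve only characters in the root lattice. We may therefore take $\mathsf G$ adjoint and use neutral components throughout. Let $I$ be the Iwahori subgroup, $\mathsf B^-$ the opposite Borel subgroup, and $\mathsf N$ its unipotent radical, with Lie algebra $\mathfrak n^-$. We abbreviate "simple normal crossings" to SNC.

### 3.1 Standard facts

**(F1) Bott–Samelson varieties** [Ku1, LSS]. A reduced word for $u$ gives a smooth projective $I$-variety $Y_u\to X_u$ with finitely many $\mathsf T$-fixed points. It has an $I$-stable SNC divisor $\partial Y_u$ whose complement is the Schubert cell $C_u$. The classes of $\mathcal O$ and $\mathcal O(-\partial Y_u)$ push forward to $\mathcal O_u$ and $\mathcal I_u$. For $u\in W^0$, they push forward to $\bar{\mathcal O}_u$ and $\bar{\mathcal I}_u$, and $C_u$ embeds in $\mathrm{Gr}$. Also
$$\mathcal O_u=\sum_{w\le u}\mathcal I_w,\qquad \mathcal I_u=\sum_{w\le u}(-1)^{\ell(u)-\ell(w)}\mathcal O_w.\tag{3}$$

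**(F2) The thick flag variety** [Kas; LSS, §3; Zh]. There is a separated scheme $\mathbf X\supset\mathrm{Fl}$ classifying $\mathsf G$-bundles on $\mathbb P^1$ with a $\mathsf B$-reduction at $0$ and a formal trivialization at $\infty$. The group $I^-=\{g\in\mathsf G[[t^{-1}]]:g(\infty)\in\mathsf B^-\}$ acts on it. The orbits $C^w$, $w\in W$, are locally closed affine schemes of codimension $\ell(w)$, with closures $\bigcup_{y\ge w}C^y$.

The quotient $\mathcal B=[I^-\backslash\mathbf X]$ is the smooth algebraic stack of bundles with Borel reductions at $0$ and $\infty$. Write $\mathcal C^w$ for its strata. A finite lower Bruhat ideal $S$ gives an open substack $\mathcal B_S$ of finite type.

**(F3) Deodhar's decomposition** [De, BD]. The intersection $C_y\cap C^w$ is empty unless $w\le y$. In that case put $d=\ell(y)-\ell(w)$. The intersection is a disjoint union of one torus $\mathbb G_m^d$ and finitely many pieces $\mathbb A^a\times\mathbb G_m^{d-2a}$ with $a\ge1$.

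**(F4) Resolution** [Ko, Chapter 3]. Resolution of singularities and principalization can be performed compatibly with smooth morphisms, so they apply to $\mathcal B_S$. For $w\in S$ we get a projective morphism $\pi:\widetilde{\mathcal B}^w\to\mathcal B_S$ with smooth source. It is an isomorphism over $\mathcal C^w$, whose preimage is the complement of an SNC divisor $E$.

**(F5) Hodge theory** [PS]. Put $\varepsilon(U)=\sum_i(-1)^i\dim\operatorname{Gr}_F^0H^i_c(U)$. This invariant is additive and multiplicative, with $\varepsilon(\mathbb A^1)=0$ and $\varepsilon(\mathbb G_m)=-1$. If $\Delta$ is an SNC divisor on a smooth projective variety $Z$, then
$$H^i(Z,\mathcal O(-\Delta))=\operatorname{Gr}_F^0H_c^i(Z\setminus\Delta).$$
In particular, a connected group acting on $(Z,\Delta)$ acts trivially on these spaces.

**Lemma 4.** Let $U$ be smooth and quasi-projective of pure dimension $d$. Suppose $U$ has a proper map to an affine variety that is injective on a dense open set. Then $(-1)^d\varepsilon(U)\ge0$.

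*Proof.* We may take the target to be $\mathbb A^m$. Choose an SNC compactification $(Z,\Delta)$ of $U$ on which the map extends to $\mathbb P^m$. The pullback $L$ of the hyperplane at infinity is nef and big. By properness its support is exactly $\Delta$, so $\lceil\delta L\rceil=\Delta$ for small rational $\delta>0$. Kawamata–Viehweg vanishing gives $H^i(Z,\mathcal O(-\Delta))=0$ for $i<d$. ∎

### 3.2 Transversality

Place $\mathrm{Gr}$ at $t=1$ and $\mathrm{Fl}$ at $t=0$. By Beauville–Laszlo gluing, $\mathrm{Gr}\times\mathrm{Fl}$ classifies bundles on $\mathbb P^1$ with a $\mathsf B$-reduction at $0$ and a trivialization away from $\{0,1\}$. Restricting the trivialization to the formal disc at $\infty$ gives a $\mathsf T$-equivariant morphism
$$\phi:\mathrm{Gr}\times\mathrm{Fl}\to\mathbf X.$$
It is injective, because a trivialization is determined by its formal germ.

Fix $v\in W^0$ and $u\in W$. Put $Y=Y_v\times Y_u$, with its product boundary $\partial Y$. Suppressing the Bott–Samelson maps, define
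$$\psi:\mathsf N\times Y\to\mathbf X,\qquad(\nu,y_1,y_0)\mapsto\phi(\nu y_1,y_0).$$
This is $\mathsf T$-equivariant, where $\mathsf T$ acts on $\mathsf N$ by conjugation.

**Lemma 5.** Let $Y'$ be $Y$ or an intersection of components of $\partial Y$. The induced map $\mathsf N\times Y'\to\mathcal B$ is smooth.

*Proof.* Source and target are smooth. So it suffices to show that the tangent space at each point surjects onto $H^1(\mathbb P^1,\mathcal A)$. Here $\mathcal A$ is the sheaf of infinitesimal automorphisms of the bundle with its two reductions.

In the Čech description, this $H^1$ is a quotient of
$$\big(\mathfrak g((t-1))\oplus\mathfrak g((t))\big)\big/\mathfrak a,$$
where $\mathfrak a$ consists of the regular maps $\xi:\mathbb P^1\setminus\{0,1\}\to\mathfrak g$ with $\xi(\infty)\in\mathfrak b^-$. The infinitesimal action of the two loop algebras induces the quotient map.

Put $\mathfrak i=\operatorname{Lie}I$. Since $Y'$ is stable under $I\times I$, the image of the tangent space at $(\nu,y)$ contains the image of
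$$\operatorname{Ad}_\nu(\mathfrak n^-+\mathfrak i)\oplus\mathfrak i=\mathfrak g[[t-1]]\oplus\mathfrak i.$$
Given a pair $(\xi_1,\xi_0)$, choose $\xi\in\mathfrak a$ with the same polar parts and with $\xi(\infty)=0$. Since $\mathfrak g=\mathfrak b+\mathfrak b^-$, we can add a constant in $\mathfrak b^-$ to $\xi$ so that $(\xi_0-\xi)(0)\in\mathfrak b$. Then $(\xi_1-\xi,\xi_0-\xi)\in\mathfrak g[[t-1]]\oplus\mathfrak i$, which proves surjectivity. ∎

### 3.3 Coefficients as Euler characteristics

Choose a finite lower ideal $S$ such that $\mathsf N\times Y$ maps into $\mathcal B_S$. For $w\in S$, define perfect complexes on $\mathcal B_S$ by
$$\eta^w=R\pi_*\mathcal O(-E),\qquad\theta^w=R\pi_*\mathcal O.$$
Since $\mathsf T\subset I^-$, their derived pullbacks to $Y$ are $\mathsf T$-equivariant. We omit pullbacks from the notation.

**Lemma 6.** The coefficients in Theorem C vanish for $w\notin S$. For $w\in S$ they are
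$$\text{(a)}\ \ \chi^{\mathsf T}(Y,\eta^w),\qquad\text{(b)}\ \ \chi^{\mathsf T}(Y,\theta^w(-\partial Y)).$$

*Proof.* For a perfect complex $\mathcal F$ on $\mathcal B_S$ and $y\in S$, let $\langle\mathcal F,y\rangle$ be the $\mathsf T$-character of its fibre at $y\in\mathbf X$. Extend this $Q$-linearly.

The map $\phi$ sends the fixed point $((t-1)^\lambda,y)$ to $(1-t^{-1})^\lambda\cdot t^\lambda y$. The factor $(1-t^{-1})^\lambda$ lies in $I^-$ and commutes with $\mathsf T$. So it changes neither the stratum nor the character of the fibre. Hence both products in Theorem C are supported on $S$, and localization on $Y$ gives
$$\chi^{\mathsf T}(Y,\mathcal F)=\langle\mathcal F,\bar{\mathcal O}_v\cdot\mathcal O_u\rangle,\qquad \chi^{\mathsf T}(Y,\mathcal F(-\partial Y))=\langle\mathcal F,\bar{\mathcal I}_v\cdot\mathcal I_u\rangle.\tag{4}$$

It remains to identify the two functionals. For $y\in S$, put $Z=Y_y\times_{\mathcal B_S}\widetilde{\mathcal B}^w$. Lemma 5 with $v=e$ shows that $Y_y$ and its boundary strata are smooth over $\mathcal B_S$. So $Z$ is empty or is smooth and projective of pure dimension $\ell(y)-\ell(w)$. The divisor $\partial Y_y+E$ on $Z$ is SNC, with complement $C_y\cap C^w$.

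By (F3), $Z$ is empty unless $w\le y$, and in that case it is irreducible and rational. For $w\le y$, flat base change and (F5) give
$$\langle\theta^w,\mathcal O_y\rangle=\chi(Z,\mathcal O)=1,\qquad\langle\eta^w,\mathcal I_y\rangle=\varepsilon(C_y\cap C^w)=(-1)^{\ell(y)-\ell(w)}.$$
Both pairings vanish otherwise. By (3), $\theta^w$ extracts the coefficient of $\mathcal I_w$, and $\eta^w$ extracts the coefficient of $\mathcal O_w$. Now apply (4). ∎

### 3.4 Proof of Theorem C

Put $(\mathcal F,D)=(\eta^w,0)$ in case (a), and $(\mathcal F,D)=(\theta^w,\partial Y)$ in case (b). The coefficient is $c=\chi^{\mathsf T}(Y,\mathcal F(-D))$, a Laurent polynomial in the $e^{\alpha_i}$. Expand it as a power series
$$c=\sum_{J\in\mathbb Z_{\ge0}^r}c_J\prod_i(1-e^{\alpha_i})^{j_i}.$$
Fix $J$ and put $d=|J|+\ell(u)+\ell(v)-\ell(w)$. We show that $(-1)^dc_J\ge0$.

**Step 1: the mixing space.** Let $\mathbb P=\prod_i\mathbb P^{j_i}$. Take the $\mathsf T$-torsor on $\mathbb P$ for which the character $e^{-\alpha_i}$ gives $\mathcal O(1)$ on the $i$th factor. A subscript $\mathbb P$ denotes an associated bundle. Let $H$ be the sum of one hyperplane from each positive-dimensional factor.

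The element $1-e^{\alpha_i}$ gives the class of a hyperplane, and $\chi(\mathbb P^m,\mathcal O(-1))=\delta_{m,0}$. Therefore
$$c_J=\chi\big(Y_{\mathbb P},\mathcal F(-D-H)\big).\tag{5}$$

**Step 2: general position.** The bundle $\mathfrak n^-_{\mathbb P}$ is globally generated. Let $\Gamma$ be its vector space of sections. Evaluation followed by the exponential gives a smooth map $\Gamma\times\mathbb P\to\mathsf N_{\mathbb P}$. Composing with $\psi$ gives
$$\Phi:\Gamma\times Y_{\mathbb P}\to(\mathsf N\times Y)_{\mathbb P}\to\mathcal B_S.$$
By Lemma 5, $\Gamma\times Y'_{\mathbb P}\to\mathbb P\times\mathcal B_S$ is smooth for each $Y'$. Hence
$$\mathcal Z=(\Gamma\times Y_{\mathbb P})\times_{\mathcal B_S}\widetilde{\mathcal B}^w$$
is smooth, and $H+\partial Y+E$ is an SNC divisor on it. The map $\mathcal Z\to\Gamma$ is projective. By generic smoothness, its fibre $Z$ over a general $\gamma$ is empty or smooth of pure dimension $d$, and the divisor restricts to an SNC divisor on $Z$.

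Let $\Delta=H+E$ in case (a), and $\Delta=H+\partial Y$ in case (b). The derived pushforward of $(\Phi^*\mathcal F)(-D-H)$ to $\Gamma$ is a perfect complex, so it has constant rank. Its rank at $0$ is (5). By flat base change, it is also the derived pushforward of $\mathcal O_{\mathcal Z}(-\Delta)$. Computing the rank at $\gamma$ gives
$$c_J=\chi(Z,\mathcal O(-\Delta))=\varepsilon(U),\qquad U=Z\setminus\Delta.$$

**Step 3: a proper map to an affine variety.** Trivialize the torsor over the affine space $A=\mathbb P\setminus H$. The dense open set $U^\circ=Z\setminus(H\cup\partial Y\cup E)$ embeds in $A\times C_v\times C_u$.

In case (b), the map $U\to A\times C_v\times C_u$ is a base change of $\pi$. It is therefore proper, with affine target, and it is injective on $U^\circ$.

In case (a), consider
$$A\times\bar X_v\times X_u\to A\times\mathbf X,\qquad(a,y_1,y_0)\mapsto\big(a,\phi(\exp(\gamma(a))y_1,y_0)\big).$$
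This map is proper, because its source is proper over $A$ and $\mathbf X$ is separated. It is also injective, and hence finite. So the preimage $U'$ of the affine scheme $A\times C^w$ is affine. Now $U$ is the preimage of $U'$ in $A\times Y$. Thus $U\to U'$ is proper, and it is injective on $U^\circ$.

In both cases Lemma 4 gives $(-1)^dc_J\ge0$.

**Step 4: the series is finite.** We have shown that $(-1)^{\ell(u)+\ell(v)-\ell(w)}c$ is a power series in the $e^{\alpha_i}-1$ with nonnegative coefficients. Set all these variables equal to $\zeta$. The result is a rational function whose only possible finite pole is $\zeta=-1$. By Pringsheim's theorem, a finite radius of convergence would force a singularity on the positive real axis. So this function is a polynomial. The specialization involves no cancellation, so only finitely many $c_J$ are nonzero. ∎

**Proof of Corollary D.** Let $w_0$ be the longest element of $W_{\rm fin}$. In the twisted group algebra $Q\rtimes W$, the class $\mathcal O_y$ is a product of Demazure idempotents. Thus $\mathcal O_y\mathcal O_{w_0}=\mathcal O_{y'}$, where $y'$ is the longest element of $yW_{\rm fin}$.

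The class $\bar{\mathcal O}_v$ acts by left multiplication in this algebra. So $\bar{\mathcal O}_v\cdot\mathcal O_{uw_0}$ is fixed by right multiplication by $\mathcal O_{w_0}$, and involves only the $\mathcal O_{ww_0}$ with $w\in W^0$. Pushforward to $\mathrm{Gr}$ commutes with the action and sends $\mathcal O_{ww_0}$ to $\bar{\mathcal O}_w$. Part 1 now follows from Theorem C(a).

Using Kato's isomorphism [Kat], Kumar proved that part 1 is equivalent to the same sign statement for $QK_{\mathsf T}(\mathsf G/\mathsf B)$, in the basis of $\mathsf B$-stable Schubert varieties and with coefficients in $\pm\mathcal P$ [Ku2, Conjecture 1.10 and Proposition 7.7]. Translating by $w_0$ gives part 2. ∎

## 4. Proof of Theorem B

We return to type A. The $\mathbf k_r$ commute [La1], so $h_r\mapsto\mathbf k_r$ defines a ring map $\kappa$ from $\mathbb Z[h_1,\dots,h_k]$ to the $0$-Hecke algebra. By (1), $\kappa(f)=\sum_w\langle f,G_w\rangle T_w$, where the pairing is the Hall pairing. The coefficient of $G_v$ in $G_w$ is therefore the coefficient of $T_w$ in $\kappa(g_v)$.

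**Signs.** By [LSS, Proposition 7.16 and Theorem 7.17], this number is the non-equivariant specialization of the coefficient of $\mathcal I_w$ in $\bar{\mathcal I}_v\cdot\mathcal I_e$. Theorem C(b) gives its sign.

**Finiteness.** Let $J_m$ be the ideal spanned by the $T_w$ with $\ell(w)\ge m$. For each $m\ge1$, we must show that $\kappa(g_v)\in J_m$ for all but finitely many $v$. We use two facts.

First, a fixed element of $W$ lies below every sufficiently long element. Indeed, proper parabolic subgroups are finite, so every long enough segment of a reduced word contains every generator.

Second, identify $W^0$ with the $k$-bounded partitions. Put $\tilde g_v=\sum_{x\in W^0,\,x\le v}g_x$ and $R_d=(d^{\,n-d})$ for $1\le d\le k$. Takigiku [Ta] proved that
$$\tilde g_{R_d\cup\lambda}=\rho_d\,\tilde g_\lambda,\qquad\text{where }\rho_d=\tilde g_{R_d}.$$

*Step 1: $\kappa(\rho_d)J_i\subset J_{i+1}$ for $i\ge1$.* Suppose $w\ne e$ has $\sigma$ left descents, so $1\le\sigma\le n-1$. Then $\mathbf k_rT_w$ equals $(-1)^r\binom\sigma rT_w$ plus longer terms. Hence $\kappa(\rho_d)T_w$ equals $c_\sigma T_w$ plus longer terms, where $c_\sigma$ depends only on $\sigma$ and $d$. We must show $c_\sigma=0$.

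Some $v\in W^0$ has exactly $\sigma$ left descents. To construct one, choose an increasing window with gaps at least $3$ and residues $1,\dots,\sigma,n,n-1,\dots,\sigma+1$. Shift all entries by one integer to normalize their sum. The left descents are the residues $i$ that precede $i+1$ in the window, and there are $\sigma$ of them.

Now $\kappa(g_v)-T_v$ lies in the left ideal spanned by the $T_w$ with $w\notin W^0$. So the coefficient of $g_v$ in $\rho_d^Ng_v$ is $c_\sigma^N$. On the other hand, $g_v$ is a combination of the $\tilde g_\lambda$ whose coefficients sum to zero, since $v\ne e$. For large $N$, the two facts show that each of the corresponding $\rho_d^N\tilde g_\lambda$ contains $g_v$ with coefficient $1$. Thus $c_\sigma^N=0$.

*Step 2: stabilization.* Every $\kappa(\tilde g_\lambda)$ lies in $1+J_1$. By Step 1,
$$\kappa(\rho_d^m\tilde g_\lambda)\equiv\kappa(\rho_d^m)\equiv\kappa(\rho_d^m\rho_{d'}^m)\equiv\kappa(\rho_{d'}^m)\pmod{J_m}$$
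for all $d,d',\lambda$. All but finitely many $k$-bounded partitions contain $m$ copies of some $R_d$. Hence $\kappa(\tilde g_v)$ is constant modulo $J_m$, apart from finitely many exceptional $v\in W^0$.

*Step 3: inversion.* Let $\bar y\in W^0$ represent the coset $yS_n$. For $x\in W^0$, we have $x\le y$ if and only if $x\le\bar y$. Möbius inversion in the Bruhat order of $W$ therefore gives
$$g_v=\sum_{y\le v}(-1)^{\ell(v)-\ell(y)}\tilde g_{\bar y}.$$
When $v$ is long enough, each exceptional coset lies entirely below $v$. Its signs sum to zero, so it contributes nothing. The signs over all of $[e,v]$ also sum to zero. By Step 2, the remaining terms cancel modulo $J_m$ after applying $\kappa$. Hence $\kappa(g_v)\in J_m$. ∎
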